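\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,esint}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\G}{\ensuremath{\mathrm{G}_2}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Rm}{\mathrm{Riem}}
\newcommand{\Rc}{\mathrm{Ric}}
\newcommand{\vol}{\mathsf{vol}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\numberwithin{equation}{section}

\begin{document}

\title{Torsion Controls the Full Curvature of a \G-Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
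\maketitle

\begin{abstract}
The \G\ Bianchi identity expresses only the $\Omega^2_7$ part of the Riemann curvature in terms of the torsion. We show that the same expression controls the \emph{whole} curvature tensor in $L^2$, on any noncollapsed ball where the torsion is bounded in $L^p$ for some $p>7$. On such a ball, with no hypothesis on the curvature or on any derivative of the torsion, the set where the harmonic radius is at most $s$ has volume $O(s^4)$. The exponent $4$ is optimal, and this estimate is false for $p=7$.

Along the way we prove Li--Yau and Bishop--Gromov inequalities under a torsion bound alone. It follows that complete \G-structures with bounded torsion are Gromov--Hausdorff precompact, and that their noncollapsed limits are regular off a closed set of locally finite $3$-dimensional measure.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

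Let $\ph$ be a \G-structure on a $7$-manifold $M$, with metric $g$, dual $4$-form $\psi$ and full torsion tensor $T$, so that $\nabla_l\ph_{ijk}=T_{lm}\psi_{mijk}$. Karigiannis~\cite{K} computed the evolution of $T$ under a general flow, and deduced from it the \G\ Bianchi identity~\cite[Theorem 4.2]{K}
\begin{equation}\label{bianchi}
(d^\nabla T)_{ijl}:=\nabla_iT_{jl}-\nabla_jT_{il}
=T_{im}T_{jn}\ph_{mnl}+\tfrac12R_{ijmn}\ph_{mnl}.
\end{equation}
This identity has since been decomposed into irreducible pieces~\cite{DGK} and extended to other structure groups~\cite{FLMS}. Its pointwise content is well understood~\cite{Br,CI,DGK}. It determines $\pi_7(\Rm)$, and hence the Ricci tensor, but it leaves a $77$-dimensional component of the curvature free. Moreover it bounds the curvature only in terms of a derivative of $T$.

We remove both limitations at the level of integral estimates. Our main result is Theorem~\ref{mainthm}. Suppose that $T$ is bounded in $L^p$, for some $p>7$, on a noncollapsed ball. Then on smaller concentric balls
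\begin{equation}\label{introeq}
\int_{B_1}|\Rm|^2\le C+C\int_{B_2}|d^\nabla T|^2,
\qquad
\Vol\{x\in B_1:\rho(x)\le s\}\le Cs^4,
\end{equation}
where $\rho$ is the harmonic radius. The constant depends only on $p$ and on the torsion and volume bounds. Nothing is assumed about the torsion class, the curvature or the topology, and the second estimate involves no derivative of $T$. Our second result, Theorem~\ref{comparisonthm}, needs no volume hypothesis. It gives almost sharp Li--Yau and Bishop--Gromov inequalities from a bound on $T$ alone.

The closest earlier result is the theorem of Jiang--Naber~\cite{JN}, which builds on~\cite{CN}. It bounds the two left hand sides in~\eqref{introeq} by $C$ and $Cs^4$ on noncollapsed manifolds with bounded Ricci curvature. Through~\eqref{bianchi} it applies when $T$ \emph{and} $\nabla T$ are bounded pointwise. For the torsion-free case see also Cheeger--Tian~\cite{CT}. However, a bound on $T$ gives no bound on the negative part of $\Rc$ in any $L^q$, as small rapidly oscillating perturbations of a flat structure show. So these results do not apply to our setting, and neither do those under integral curvature bounds, such as~\cite{PW,Q}. Ricci bounds with a term in divergence form have been studied in the Bakry--\'Emery case~\cite{ZZ2} and for scalar distributions~\cite{St}, whereas here the term is the divergence of a general $3$-tensor.

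Within \G-geometry, the compactness theorem of Lotay--Wei~\cite[Theorem 7.1]{LW} assumes bounds on the injectivity radius and on all derivatives of the curvature and torsion. For closed \G-structures on a compact manifold, Chern--Weil theory gives a global $L^2$ curvature formula involving $p_1(M)\cup[\ph]$, as in~\cite{CI}. The noncollapsing and pseudolocality theorems of~\cite{Chen,HY} assume a torsion bound, but they concern solutions of Ricci-like flows. We use no evolution equation, so our estimates apply to the time slices of any flow.

In Section~\ref{divsec} we put~\eqref{bianchi} into the form that we need. Section~\ref{comparisonsec} contains the comparison geometry. In Section~\ref{noncollapsedsec} we construct a monotone entropy, and use the cross product to show that four almost parallel vector fields force regularity. Section~\ref{fullsec} proves~\eqref{introeq}. Section~\ref{applicationsec} gives applications to limits and to general flows, and examples showing sharpness.

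\subsection{Notation and Conventions}

We use the sign conventions of~\cite{K}, and write tensors in orthonormal frames unless coordinates are mentioned. Manifolds are connected, \G-structures are smooth, and $\Delta=\Div\nabla$. Integrals are taken with respect to $\vol$, and $\fint$ denotes an average. The geodesic ball $B=B(x,r)$ has volume $V(x,r)$, and $\lambda B=B(x,\lambda r)$. Balls in $\R^3$ are written $\BB(\xi,r)$, and $\omega_7$ is the volume of the unit ball in $\R^7$.

An exponent $7<p<\infty$ is fixed throughout. The \emph{harmonic radius} $\rho(x)$ is the supremum of those $r$ for which $B(x,r)$ has compact closure and carries a harmonic coordinate chart with
\[
\sup|g_{ij}-\delta_{ij}|+r^{1-7/p}\|\partial g_{ij}\|_{L^p}\le\eps_0 .
\]
Here $\eps_0$ is a small absolute constant, fixed in Lemma~\ref{locallemma}. The function $\rho$ is positive and $1$-Lipschitz. In such a chart $\partial\ph=\Gamma*\ph+T*\psi$, where $\Gamma$ denotes the Christoffel symbols, so an $L^p$ bound on $T$ bounds $\ph$ in $W^{1,p}$.

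\section{The Bianchi identity in divergence form}\label{divsec}

This section records how the torsion enters the Bochner formula, and how local questions reduce to compact manifolds.

\begin{lemma}\label{divlemma}
There is an absolute constant $c_0$ such that, with $a=c_0|T|$,
\begin{equation}\label{ricbound}
|\Rc|\le c_0|d^\nabla T|+a^2 .
\end{equation}
Moreover there is a smooth $3$-tensor $A$ with $|A|\le a$ such that every vector field $Y$ satisfies
\begin{equation}\label{ricdiv}
\boxed{\ \big|\Rc(Y,Y)-\Div\big(A(\cdot,Y,Y)\big)\big|\le 2a|Y||\nabla Y|+a^2|Y|^2\ }
\end{equation}
\end{lemma}
\begin{proof}
Contracting~\eqref{bianchi} gives~\cite[Proposition 4.15]{K}
\[
R_{jk}=(\nabla_iT_{jm}-\nabla_jT_{im})\ph_{mki}-T_{jl}T_{lk}+T_{ll}T_{jk}-T_{jn}T_{lm}\psi_{lmnk},
\]
which implies~\eqref{ricbound}. Put $A_{ijk}=T_{jm}\ph_{mki}-g_{ij}T_{lm}\ph_{mkl}$. Since $\nabla\ph$ is linear in $T$, the tensor $R_{jk}-\nabla_iA_{ijk}$ is quadratic in $T$. Now~\eqref{ricdiv} follows from the product rule.
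\end{proof}

\begin{lemma}\label{localizelemma}
Every relatively compact ball in $(M,\ph)$ is also a ball in some compact manifold with \G-structure. If $\varrho>0$ is smooth, then $\tilde\ph=\varrho^{-3}\ph$ has metric $\tilde g=\varrho^{-2}g$, and its torsion satisfies
\begin{equation}\label{conformal}
|\tilde T|_{\tilde g}\le\varrho|T|+\sqrt6\,|d\varrho| .
\end{equation}
\end{lemma}
\begin{proof}
If $M$ is noncompact, take a compact smooth domain containing the closed ball in its interior. The spin structure and the metric extend from a neighbourhood of the closed ball to the double of this domain. The unit spinor defining $\ph$ extends too, because the spinor bundle has rank $8>7$. For the second claim, the transformation rules in~\cite[Section 2.3]{K} give $\tilde T=\varrho^{-1}(T-\nabla\log\varrho\lrcorner\,\ph)$.
\end{proof}

\section{Comparison geometry under a torsion bound}\label{comparisonsec}

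In this section $M$ is compact, except in Corollary~\ref{completecor}. We write $K_t=K_t(x,\cdot)$ for the heat kernel and $d=d(x,\cdot)$, and we set
\[
k(\tau)=\sup_x\int_0^\tau\!\!\int_M\big(a|\nabla K_t|+a^2K_t\big)\,dt .
\]
On a fixed compact manifold $\int|\nabla K_t|=O(t^{-1/2})$, so $k$ is continuous and $k(0)=0$.

\subsection{A Li--Yau inequality}

\begin{prop}\label{LYprop}
Let $0<\delta\le\frac1{100}$ and $k(\tau)\le10^{-4}\delta^4$. Then every positive solution $u$ of the heat equation on $M\times(0,\tau]$ satisfies
\begin{equation}\label{LY}
\boxed{\ (1-3\delta)|\nabla\log u|^2-\partial_t\log u\le\frac{7}{2(1-5\delta)t}\ }
\end{equation}
\end{prop}
\begin{proof}
After a small shift in time we may assume that $u$ is smooth and positive up to $t=0$. Fix $\lambda>0$ and put
\[
f=\log u,\qquad e=|\nabla f|^2+\lambda,\qquad \nu=e^{-1/2}\nabla f,\qquad U=A(\cdot,\nu,\nu).
\]
Then $|U|\le a$ and $|\nabla\nu|\le e^{-1/2}|\nabla^2f|$. Applying~\eqref{ricdiv} to $\nu$ gives
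\[
\Rc(\nabla f,\nabla f)\ge e\,(\Div U-2a^2/\delta)-\delta|\nabla^2f|^2 .
\]
Let $\Box=\partial_t-\Delta$ and $\mathcal L=\Box-2\nabla f\cdot\nabla$. Then $\mathcal L\partial_tf=0$, and by the Bochner formula
\begin{equation}\label{Le}
\mathcal Le\le-2(1-\delta)|\nabla^2f|^2+e\,(-2\Div U+4a^2/\delta).
\end{equation}

Put $m=8/\delta^2$ and $k=k(\tau)$. We claim that there is a function $\phi$ with
\begin{equation}\label{phieq}
\Box\phi\ge m|\nabla\phi|^2-2\Div U+ma^2,\qquad|\phi|\le\delta/2 .
\end{equation}
Let $\mathcal GF$ be the solution of $\Box w=F$ with $w(0)=0$, and let $\phi_1=\mathcal G(-2\Div U)$. Integrating by parts in Duhamel's formula gives $|\phi_1|\le2k$. Also
\[
\Box\phi_1^2=-4\Div(\phi_1U)+4\langle U,\nabla\phi_1\rangle-2|\nabla\phi_1|^2
\le-4\Div(\phi_1U)+4a^2-|\nabla\phi_1|^2 .
\]
Applying $\mathcal G$ gives $\mathcal G|\nabla\phi_1|^2\le8k^2+4k\le12k$. Thus $q=2m|\nabla\phi_1|^2+ma^2$ satisfies $\mathcal Gq\le25mk$. Solve $\Box w=2mqw$ with $w(0)=1$. From $w=1+2m\mathcal G(qw)$ and $m^2k\le\frac1{100}$ we get $1\le w\le1+100m^2k$. So $\phi_2=\frac1{2m}\log w$ satisfies $0\le\phi_2\le50mk$ and $\Box\phi_2=q+2m|\nabla\phi_2|^2$. Then $\phi=\phi_1+\phi_2$ satisfies~\eqref{phieq}.

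Let $J=(1-2\delta)\exp(-\phi)$, so that $1-3\delta\le J\le1-\delta$. We have
\[
J^{-1}\mathcal L(Je)=\mathcal Le-e\,\Box\phi+2e\langle\nabla f,\nabla\phi\rangle-e|\nabla\phi|^2+2\langle\nabla\phi,\nabla e\rangle .
\]
The cross terms are estimated by
\[
2e\langle\nabla f,\nabla\phi\rangle\le\frac{\delta^2}7e^2+\frac7{\delta^2}e|\nabla\phi|^2,
\qquad
2\langle\nabla\phi,\nabla e\rangle\le2\delta|\nabla^2f|^2+\frac2\delta e|\nabla\phi|^2 .
\]
With~\eqref{Le} and~\eqref{phieq}, this yields
\[
\mathcal L(Je)\le\frac J7\big(-2(1-2\delta)(\Delta f)^2+\delta^2e^2\big).
\]
Let $P=Je-\partial_tf-\lambda$. Then $-\Delta f=P+(1-J)e$. Wherever $P>0$ we therefore have $(\Delta f)^2\ge P^2+\delta^2e^2$, and hence $\mathcal LP\le-\frac27(1-5\delta)P^2$. The maximum principle applied to $tP$ gives $tP\le7/(2(1-5\delta))$. Letting $\lambda\to0$ proves~\eqref{LY}.
\end{proof}

\begin{rmk}
The idea of inserting an auxiliary weight $J$ in the argument of Li--Yau~\cite{LY} is due to Zhang--Zhu~\cite{ZZ1}; see also Carron~\cite{Ca}. There the weight absorbs a function. Here it absorbs the divergence of a vector field which depends on the solution.
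\end{rmk}

\begin{lemma}\label{kernellemma}
Suppose~\eqref{LY} holds on $(0,\tau]$ for all $u$, with $\delta\le\frac1{100}$. Then, with absolute constants, $V(x,2r)\le CV(x,r)$ for $r\le4\sqrt\tau$, the Poincar\'e inequality $\int_B|w-\fint_Bw|^2\le Cr^2\int_B|\nabla w|^2$ holds on balls of radius $r\le\sqrt\tau/2$, and
\begin{equation}\label{fisher}
\int|\nabla\log K_t|^2K_t\le4/t,\qquad\int d^2K_t\le16t\qquad(t\le\tau).
\end{equation}
Moreover, for $t\le\tau/3$,
\begin{equation}\label{gauss}
-C\Big(1+\frac d{\sqrt t}+\frac{\delta d^2}t\Big)\le\log\big(V(x,\sqrt t)K_t\big)+\frac{d^2}{4t}\le C\Big(1+\frac d{\sqrt t}\Big).
\end{equation}
\end{lemma}
\begin{proof}
These deductions are standard. Integrating~\eqref{LY} against $K_t$ gives the first part of~\eqref{fisher}. The second part follows from $\frac d{dt}\int d^2K_t=-2\int d\,\langle\nabla d,\nabla K_t\rangle$ and Cauchy--Schwarz. Integrating~\eqref{LY} along geodesics gives the Harnack inequality
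\[
u(y,s)\le u(z,t)\,(t/s)^4\exp\frac{d(y,z)^2}{4(1-3\delta)(t-s)}\qquad(s<t\le\tau).
\]
At least half of the mass of $K_t$ lies in $B(x,6\sqrt t)$. So for $t\le\tau/2$,
\[
c/V(x,6\sqrt t)\le K_{2t}(x,x)\le K_t(x,x)\le C/V(x,12\sqrt t).
\]
This gives doubling, and~\eqref{gauss} on the diagonal. The lower bound in~\eqref{gauss} now follows from the Harnack inequality with $s=t^2/(2t+d^2)$.

For the upper bound at $y$, let $l=t/(d+\sqrt t)$. The Harnack inequality in both variables and the Davies--Gaffney estimate~\cite{D} give
\[
K_t(x,y)\le C\fint_{B(x,l)}\fint_{B(y,l)}K_{t+2l^2}
\le\frac{C}{\sqrt{V(x,l)V(y,l)}}\exp\Big(-\frac{(d-2l)_+^2}{4(t+2l^2)}\Big).
\]
The exponent is at most $C-d^2/4t$. By doubling, both volumes are at least $V(x,\sqrt t)\exp(-C-Cd/\sqrt t)$. Finally, two-sided Gaussian bounds imply the Poincar\'e inequality~\cite[Section 5.5]{SC}.
\end{proof}

\subsection{Volume comparison}

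\begin{defn}
We say that $\ph$ has \emph{$\eps$-small torsion at scale $R$} if
\begin{equation}\label{small}
r\Big(\fint_{B(x,r)}|T|^p\Big)^{1/p}\le\kappa(r):=\eps\,(r/R)^{1-7/p}
\qquad\text{for all $x$ and all $r\le R$.}
\end{equation}
\end{defn}

In particular~\eqref{small} holds if $|T|\le\eps/R$.

\begin{thm}\label{comparisonthm}
There are $\eps(p)>0$ and $C=C(p)$ with the following property. Let $M$ be compact, let~\eqref{small} hold with $\eps\le\eps(p)$, and let $r\le R$. Then
\begin{equation}\label{kbound}
k(r^2)\le C\kappa(r),\qquad\Big(\int a^pK_{r^2}\Big)^{1/p}\le C\kappa(r)/r .
\end{equation}
Hence~\eqref{LY} holds on $(0,r^2]$ with $\delta=C\kappa(r)^{1/4}$. Moreover, for $0<s\le r$ and $0<\sigma\le1$,
\begin{equation}\label{BG}
\boxed{\ \frac{V(x,r)}{r^7}\le(1+\sigma)^7\exp\big(C_\sigma\kappa(r)^{1/12}\big)\frac{V(x,s)}{s^7}\ }
\end{equation}
where $C_\sigma$ depends only on $p$ and $\sigma$.
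\end{thm}
\begin{proof}
Let $\tau\le R^2$ be maximal with $k(\tau)\le10^{-12}$. Then Lemma~\ref{kernellemma} applies. For $t\le\tau$, the semigroup property, \eqref{gauss} and a covering by balls of radius $\sqrt t$ give
\[
\int a^pK_t\le\sup_y\int a^pK_{t/3}(y,\cdot)\le C\sup_y\fint_{B(y,\sqrt t)}a^p\le C\big(\kappa(\sqrt t)/\sqrt t\big)^p .
\]
By~\eqref{fisher} and H\"older's inequality, $\int(a|\nabla K_t|+a^2K_t)\le C\kappa(\sqrt t)/t$. Since $p>7$, this integrates to $k(t)\le C\kappa(\sqrt t)$. If $\eps(p)$ is small, then $k(\tau)<10^{-12}$. Therefore $\tau=R^2$, which proves~\eqref{kbound}.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac12(1+\sigma)^2,\infty)$. Put $\Phi(r)=\int\chi(d^2/2r^2)$, so that $V(x,r)\le\Phi(r)\le V(x,(1+\sigma)r)$. It suffices to show that
\begin{equation}\label{Phieq}
r\Phi'(r)\le\big(7+C_\sigma\kappa(r)^{1/12}\big)\Phi(r),
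\end{equation}
since~\eqref{BG} follows by integrating from $s/(1+\sigma)$ to $r$.

Rescale so that $r=1$. Let $\delta=C\kappa(1)^{1/4}$ and $t_0=\delta^{2/3}$. For $t\in[t_0,2t_0]$ put $b=-2t\log(V(x,\sqrt{t_0})K_t)$. By~\eqref{gauss}, $\chi(b)$ is supported in $B(x,3)$, and $|b-\frac12d^2|\le C\delta^{1/3}$ there. The inequality~\eqref{LY} and the heat equation give
\begin{equation}\label{beqs}
\Delta b\le7+C\delta+C\delta|\nabla b|^2/t,\qquad|\nabla b|^2=2b+2t(\Delta b-\partial_tb).
\end{equation}
By~\eqref{LY} and~\eqref{gauss}, we also have on $B(x,3)$
\begin{equation}\label{timeavg}
\int_{t_0}^{2t_0}|\nabla b|^2\frac{dt}t\le Ct_0\Big(C+\log\frac{K_{2t_0}}{K_{t_0}}\Big)\le C .
\end{equation}
Using the identity in~\eqref{beqs} and integrating by parts twice,
\[
\int\chi(b)\Delta b=-\int\chi'(b)|\nabla b|^2
=-\int2b\chi'(b)+2t\int\chi''(b)|\nabla b|^2+2t\frac d{dt}\int\chi(b).
\]
Average this over $[t_0,2t_0]$ with respect to $dt/t$. By~\eqref{beqs} and~\eqref{timeavg}, the left side is at most $7\Phi(1)+C_\sigma\delta^{1/3}V(x,3)$. Up to errors of the same size, the first term on the right is $\Phi'(1)$ and the other two vanish. For the last term, this is because $b$ is close to $\frac12d^2$ at both endpoints. Doubling now gives~\eqref{Phieq}.
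\end{proof}

\begin{cor}\label{completecor}
For each $\sigma>0$ there is $c(\sigma)>0$ such that, if $(M,\ph)$ is complete and $|T|\le\Lambda$, then
\[
r^{-7}V(x,r)\le(1+\sigma)\,s^{-7}V(x,s)\qquad\text{for }0<s\le r\le c(\sigma)/\Lambda .
\]
For fixed $\Lambda>0$, these manifolds are precompact in the pointed Gromov--Hausdorff topology.
\end{cor}
\begin{proof}
Apply Lemma~\ref{localizelemma} to a very large ball about $x$. Choose $\varrho\le1$ equal to $1$ on $B(x,r)$ and to a very small constant outside the large ball, with $|d\varrho|\le\Lambda/3$. By~\eqref{conformal} we obtain a compact manifold with $|\tilde T|\le2\Lambda$ which contains $B(x,r)$. Now use~\eqref{BG} with $p=8$. The last claim follows from Gromov's criterion.
\end{proof}

\section{Noncollapsed \G-structures}\label{noncollapsedsec}

From here to the end of Section~\ref{packingsec} we assume that $M$ is compact, that~\eqref{small} holds with $\eps=\eps(p)$, and that $V(x,r)\ge vr^7$ for all $x$ and all $r\le R$. Constants $c,C$ depend only on $p$ and $v$, and subscripts indicate further dependence.

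We rescale so that $R$ is at least a large constant depending on $p$ and $v$, and we only consider radii $r\le10^4$. Thus $\kappa(r)$ is as small as we need. By~\eqref{BG}, $V(x,r)$ is comparable to $r^7$. Together with the Poincar\'e inequality, this gives the Sobolev inequality $\|w\|_{L^{14/5}}\le C\|\nabla w\|_{L^2}$ for $w\in W_0^{1,2}(B(x,r))$; see~\cite[Theorem 5.1]{HK}.

\subsection{Estimates for harmonic functions}

\begin{lemma}\label{ellipticlemma}
Let $B=B(x,r)$ and let $w$ be a smooth function.
\begin{enumerate}
\item[(a)] $\fint_{\frac12B}|\nabla^2w|^2\le C\fint_B(|\Delta w|^2+r^{-2}|\nabla w|^2)$.
\item[(b)] If $\Delta w$ is constant on $B$, then $\sup_{\frac12B}|\nabla w|^2\le C\fint_B|\nabla w|^2$.
\item[(c)] Suppose $\Delta w=0$ and $|\nabla w|\le1$ on $2B$. Put $B_i=2^{-i}B$ and
\[
H_i(w)^2=(2^{-i}r)^2\fint_{B_i}|\nabla^2w|^2,\qquad S_j=\sum_{i=0}^jH_i(w)^2 .
\]
Then $S_j\le C$, and $\big|\fint_{B_j}|\nabla w|^2-\fint_B|\nabla w|^2\big|\le C(\sqrt{S_j}+\kappa(r))$.
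\end{enumerate}
\end{lemma}
\begin{proof}
Take $r=1$ and write $\kappa=\kappa(1)$. Let $\chi$ be a Lipschitz cutoff supported in $B$ and equal to $1$ on $\frac12B$. Put $e=|\nabla w|^2$. By the Bochner formula and~\eqref{ricdiv},
\begin{equation}\label{bochner}
\tfrac12\Delta e=|\nabla^2w|^2+\langle\nabla w,\nabla\Delta w\rangle+\Div U+\Theta,
\end{equation}
where $|U|\le ae$ and $|\Theta|\le\frac12|\nabla^2w|^2+3a^2e$.

(a) Multiply by $\chi^2$ and integrate by parts. The only unusual term is $C\int\chi^2a^2e$. By the H\"older and Sobolev inequalities it is at most $C\kappa^2\int|\nabla(\chi|\nabla w|)|^2$, and its second order part can be absorbed.

(b) We have $\Delta e\ge2\Div U-6a^2e$, where $|U|\le ae$ and $a$ is bounded in $L^p$ with $p>7$. Moser iteration applies as in~\cite[Theorem 8.17]{GT}, since it uses only the Sobolev inequality.

(c) By (a), $H_0\le C$. Let $j\ge1$, $s=2^{-j}$, $e_i=\fint_{B_i}e$ and $G=\int_{s^2}^1K_t\,dt$. By~\eqref{gauss}, $G$ is comparable to $\max(d,s)^{-5}$ on $B$. Hence $I=\int\chi G|\nabla^2w|^2$ satisfies $c(S_j-H_0^2)\le I\le CS_j$. Green's formula gives
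\[
\int\chi(e-e_0)(K_1-K_{s^2})=\int\chi G\Delta e+\int\langle\nabla\chi,G\nabla e-(e-e_0)\nabla G\rangle .
\]
On the support of $\nabla\chi$ we have $K_t\le C$. So by the Poincar\'e inequality and~\eqref{fisher}, the last integral is $O(H_0)$. The same is true of $\int\chi(e-e_0)K_1$. By~\eqref{bochner} and~\eqref{kbound}, $\int\chi G\Delta e$ lies between $I-C\kappa$ and $3I+C\kappa$. Therefore
\[
I-C(H_0+\kappa)\le\int\chi(e_0-e)K_{s^2}\le3I+C(H_0+\kappa).
\]
Since $0\le e\le1$, we conclude that $S_j\le C$.

Finally, the Poincar\'e inequality gives $\fint_{B_i}|e-e_j|\le C(j-i+1)\sqrt{S_j}$ for $i\le j$. Summing over dyadic annuli with the Gaussian upper bound, we get $\int\chi|e-e_j|K_{s^2}\le C\sqrt{S_j}$. As $\int\chi K_{s^2}\ge c$, the second claim follows.
\end{proof}

\subsection{Entropy and cone functions}

Let $f=-\log K_t(x,\cdot)$. Following Ni~\cite{Ni}, set
\[
\mathcal W(x,t)=\int(t|\nabla f|^2+f)K_t-\tfrac72\log t,\qquad
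\mathcal E(x,t)=\int\big|t\nabla^2f-\tfrac12g\big|^2K_t .
\]

\begin{lemma}\label{entropylemma}
For a suitable constant $C_1$, the scale invariant quantity $\cN(x,r)=C_1\kappa(r)-\mathcal W(x,r^2)$ satisfies
\[
|\cN|\le C,\qquad r\partial_r\cN\ge\mathcal E(x,r^2)+\kappa(r)\qquad(0<r\le1).
\]
\end{lemma}
\begin{proof}
The bound follows from~\eqref{fisher} and~\eqref{gauss}. Ni's entropy formula~\cite{Ni} reads
\[
t\partial_t\mathcal W=-2\mathcal E-2t^2\int\Rc(\nabla f,\nabla f)K_t .
\]
Take norms with respect to $K_t\,\vol$, and let $X=\|\nabla^2f\|_2$. Since $\nabla K_t=-K_t\nabla f$, integration by parts gives
\[
\|\nabla f\|_4^4=\int\big(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\big)K_t\le5X\|\nabla f\|_4^2 .
\]
So $\|\nabla f\|_4^2\le5X$. Also $tX\le\sqrt{\mathcal E}+2$, and $\|a\|_4\le C\kappa(\sqrt t)/\sqrt t$ by~\eqref{kbound}. Hence~\eqref{ricdiv} and H\"older's inequality give
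\begin{align*}
t^2\Big|\int\Rc(\nabla f,\nabla f)K_t\Big|
&\le t^2\int\big(a|\nabla f|^3+2a|\nabla f||\nabla^2f|+a^2|\nabla f|^2\big)K_t\\
&\le C\kappa(\sqrt t)(1+\mathcal E).
\end{align*}
Thus $t\partial_t\mathcal W\le-\mathcal E+C\kappa(\sqrt t)$. The lemma follows because $r\kappa'=(1-7/p)\kappa$.
\end{proof}

\begin{lemma}\label{conelemma}
For each $\zeta\in(0,\frac12)$ there are $L\ge1/\zeta$ and $\delta_\zeta>0$ with the following property. For $r\le1$ put
\[
D(y,r)=\cN(y,r)-\cN(y,r/L).
\]
Then $\kappa(r)\le CD(y,r)$. If $D(y,r)\le\delta_\zeta$, then $\kappa(r)\le\zeta$, and there is a function $b_y$ on $B(y,300r)$ with
\begin{gather*}
\Delta b_y=7,\qquad|\nabla b_y|\le Cr,\qquad|b_y-\tfrac12d(y,\cdot)^2|\le\zeta r^2,\\
\fint_{B(y,300r)}|\nabla^2b_y-g|^2\le C_\zeta D(y,r)\le\zeta .
\end{gather*}
\end{lemma}
\begin{proof}
The bound on $\kappa$ follows from Lemma~\ref{entropylemma}. Take $r=1$ and write $D=D(y,1)$. By the same lemma there is $t\in[L^{-2},4L^{-2}]$ with $\mathcal E(y,t)\le2D$. Put $b=-2t\log(V(y,\sqrt t)K_t(y,\cdot))$. On $B=B(y,2400)$, the estimate~\eqref{gauss} gives
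\[
|b-\tfrac12d(y,\cdot)^2|\le C/L+CD^{1/4},\qquad K_t\ge c_L .
\]
Hence $\fint_B|\nabla^2b-g|^2\le C_LD$.

Solve $\Delta b_y=7$ with $b_y-b\in W_0^{1,2}(B)$. The energy estimate gives $\|b_y-b\|_{W^{1,2}}^2\le C_LD$, and Lemma~\ref{ellipticlemma}(a) then gives the Hessian bound. By choosing $L$ large and then $\delta_\zeta$ small, we make $b_y-\frac12d(y,\cdot)^2$ as small as we like in $L^2(B)$. The Caccioppoli inequality and Lemma~\ref{ellipticlemma}(b) give $|\nabla b_y|\le C$ on $\frac14B$. This turns smallness in $L^2$ into uniform smallness.
\end{proof}

When $D(y,r)\le\delta_\zeta$ we say that $y$ is \emph{pinched} at scale $r$. From now on $\Psi$ denotes any quantity which tends to $0$ with $\zeta$ when the other parameters are fixed. The gradients of the functions $b_y$ obey an approximate law of cosines.

\begin{lemma}\label{cosinelemma}
If $y,z\in B(x,100r)$ are pinched at scale $r$, possibly with $y=z$, then
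\begin{equation}\label{cosine}
\fint_{B(x,200r)}\Big|\langle\nabla b_y,\nabla b_z\rangle-\tfrac12\big(d(y,\cdot)^2+d(z,\cdot)^2-d(y,z)^2\big)\Big|^2\le\Psi r^4 .
\end{equation}
Consequently, for fixed $m$, any $m$ pinched points of $B(x,100r)$ together with one arbitrary point $w$ of that ball can be mapped into a Euclidean space so that mutual distances change by at most $\Psi r$.
\end{lemma}
\begin{proof}
Take $r=1$ and let $F=\langle\nabla b_y,\nabla b_z\rangle-b_y-b_z$. Then
\[
\nabla F=(\nabla^2b_y-g)\nabla b_z+(\nabla^2b_z-g)\nabla b_y ,
\]
so $F$ is within $C\sqrt\zeta$ of a constant in $L^2$. Let $s=\zeta^{1/10}$. On $B(y,4s)$ we have $|b_y|\le Cs^2$. So $|\nabla b_y|\le Cs$ on $B(y,s)$, by the Caccioppoli inequality and Lemma~\ref{ellipticlemma}(b). Thus $F=-\frac12d(y,z)^2+O(s)$ on $B(y,s)$. This identifies the constant up to $O(s+\sqrt{\zeta s^{-7}})$, and~\eqref{cosine} follows.

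Now average~\eqref{cosine} over a small ball about $w$. We find that the matrix
\[
\tfrac12\big(d(w,y_\alpha)^2+d(w,y_\gamma)^2-d(y_\alpha,y_\gamma)^2\big)
\]
is within $\Psi$ of a positive semidefinite matrix. The latter is the Gram matrix of some vectors $\bar y_\alpha\in\R^m$. Send $y_\alpha$ to $\bar y_\alpha$ and $w$ to $0$.
\end{proof}

\subsection{Two regularity criteria}

The first criterion adapts Anderson's argument~\cite{A} to one derivative less.

\begin{lemma}\label{andersonlemma}
There is $\eps_1>0$ such that, if $r\le2$, $\kappa(r)\le\eps_1$ and $V(x,r)\ge(1-\eps_1)\omega_7r^7$, then $\rho(x)\ge\eps_1^2r$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples with constants $\eps_i\to0$, rescaled so that $r=1$. By~\eqref{BG}, $V(y,s)\ge(1-o(1))\omega_7s^7$ for all $y\in B(x_i,\eps_i)$ and $s\le1$. Let $y_i$ minimize $\rho(y)/(\eps_i-d(x_i,y))$ on $B(x_i,\eps_i)$. The minimum is less than $\eps_i$. Rescale again so that $\rho(y_i)=1$. Then $\rho\ge\frac12$ on balls about $y_i$ whose radii tend to infinity, and $T_i\to0$ in $L^p_{\rm loc}$. A subsequence converges, in harmonic charts, uniformly and weakly in $W^{1,p}$ to a complete limit.

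In harmonic coordinates the Ricci equation, written with the tensor $A$ of Lemma~\ref{divlemma}, takes the form
\[
\partial_m(g^{mn}\partial_ng_{jk})=-2\,\partial_m(g^{mn}A_{njk})+F_{jk}.
\]
Here $A\to0$ in $L^p$, and $F$ is quadratic in $\partial g$ and $T$, hence bounded in $L^{p/2}$. Since $p>7$, the embedding $L^{p/2}\subset W^{-1,p}$ is compact. The interior $W^{1,p}$ estimate for divergence form operators with equicontinuous coefficients now shows that the convergence is strong in $W^{1,p}_{\rm loc}$.

The limit is therefore weakly Ricci-flat in harmonic coordinates, and so it is smooth. Its balls have at least Euclidean volume, so it is $\R^7$. The harmonic radius is continuous under strong $W^{1,p}$ convergence~\cite[Proposition 1.1]{AC}. This contradicts $\rho(y_i)=1$.
\end{proof}

\begin{prop}\label{fourprop}
For each $\theta>0$ there is $c_\theta>0$ with the following property. Let $X_1,\dots,X_4$ be vector fields on $B(x,r)$, $r\le100$, with
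\[
|X_\alpha|\le1,\qquad\Big(\fint\langle X_\alpha,X_\gamma\rangle\Big)\ge\theta\,\mathrm{Id},\qquad r^2\fint|\nabla X_\alpha|^2\le c_\theta .
\]
Then $\rho(x)\ge c_\theta r$.
\end{prop}
\begin{proof}
Take counterexamples with constants $c_i\to0$. Since $\cN$ is bounded and monotone, for each $\zeta$ the point $x_i$ is pinched at some scale between $c_\zeta r_i$ and $r_i/300$. Letting $\zeta_i\to0$ slowly, we find pinched scales $s_i$ with $c_i^{1/20}\le s_i/r_i\le1/300$. Rescale so that $s_i=1$, and drop the index $i$.

Then $\rho(x)\to0$ and $\kappa(1)\to0$. On $B=B(x,8)$ we have $\nabla X_\alpha\to0$ in $L^2$. By the Poincar\'e inequality on the original ball, the Gram matrix of the $X_\alpha$ converges in $L^2(B)$, along a subsequence, to a constant positive definite matrix. Since $T\to0$ in $L^p$, the covariant derivatives of the cross products $X_\alpha\times X_\gamma$ also tend to $0$ in $L^2(B)$. So we may assume that the Gram matrix of all ten fields converges in $L^2(B)$ to a constant matrix.

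This limit is the Gram matrix of four independent vectors in $\R^7$ and their cross products. Such vectors span $\R^7$. Indeed, if a unit vector $n$ were orthogonal to all ten, then the first four would span an isotropic subspace for the symplectic form $n\lrcorner\,\ph$ on the $6$-dimensional space $n^\perp$, which is impossible. Taking constant linear combinations, we obtain bounded fields $Y_1,\dots,Y_7$ with
\[
\nabla Y_\alpha\to0,\qquad\langle Y_\alpha,Y_\gamma\rangle\to\delta_{\alpha\gamma}\qquad\text{in }L^2(B).
\]
By the Poincar\'e inequality, after a change of sign, $\vol(Y_1,\dots,Y_7)\to1$ in $L^2(B)$.

Let $w_\alpha=\langle Y_\alpha,\nabla b_x\rangle$. Then $\nabla w_\alpha-Y_\alpha\to0$ in $L^2$. By~\eqref{cosine}, $\sum w_\alpha^2-d(x,\cdot)^2\to0$ in $L^2$. Let $u_\alpha$ be harmonic with $u_\alpha-w_\alpha\in W_0^{1,2}(B)$. Since $\Div Y_\alpha\to0$ in $L^2$, we have $u_\alpha-w_\alpha\to0$ in $W^{1,2}$. By Lemma~\ref{ellipticlemma}(b), the maps $u=(u_1,\dots,u_7)$ have uniformly bounded gradient on $\frac12B$. Hence $|u|-d(x,\cdot)\to0$ uniformly on $B(x,3)$, and $\det du\to1$ in $L^1$ there.

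Thus $u$ maps $\Omega=\{y\in B(x,2):|u(y)|<1\}$ properly into the unit ball of $\R^7$, with some degree $m\in\mathbb Z$, and
\[
m\,\omega_7=\int_\Omega\det du=\Vol(\Omega)+o(1).
\]
Since $\Omega\supset B(x,\frac12)$ has volume bounded below, $m\ge1$. Since $\Omega\subset B(x,1+o(1))$, Lemma~\ref{andersonlemma} applies. This contradicts $\rho(x)\to0$.
\end{proof}

\begin{rmk}
The use of parallel forms to produce extra splitting directions on a cone comes from the study of limits with special holonomy~\cite{Ch,CT}. Approximating $\frac12d^2$ by a function with Hessian close to $g$ goes back to~\cite{CC}, and bounding the error linearly by an entropy drop is an idea from~\cite{CJN}.
\end{rmk}

\section{The full curvature in terms of the torsion}\label{fullsec}

In this section we prove the main theorem. We first estimate the curvature at the scale of the harmonic radius, and then show that these local contributions can be summed.

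\subsection{The local estimate}

Define a scale invariant, lower semicontinuous function by
\[
\fe(x)=\rho(x)^{-5/2}\,\|\Rm\|_{W^{-1,2}(B(x,\rho(x)/100))},
\]
where the norm is dual to $\|\nabla\Xi\|_{L^2}$ on compactly supported tensors $\Xi$. In a harmonic chart at unit scale, $\Gamma$ is bounded in $L^7$. By the Sobolev inequality this norm is then equivalent to the Euclidean one, and multiplication by $W^{1,p}$ functions is bounded on $W^{-1,2}$.

\begin{lemma}\label{locallemma}
We have $\fe\le C$ and, with $\rho=\rho(x)$,
\[
\int_{B(x,\rho/200)}|\Rm|^2\le C\fe(x)^2\rho^3+C\int_{B(x,\rho/100)}|\Rc|^2 .
\]
The same holds with $\rho$ replaced by any smaller radius and $\fe(x)$ replaced by $1$.
\end{lemma}
\begin{proof}
Scale so that $\rho=1$. The bound on $\fe$ follows from $\Rm=\partial\Gamma+\Gamma*\Gamma$. Let $\chi$ be a cutoff between the two balls which is smooth in the chart. Regard $\omega=\chi R_{ijkl}$ as a collection of $2$-forms on $\R^7$ in the indices $i,j$. The Fourier transform gives
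\[
\|\omega\|_{L^2}\le C\big(\|d\omega\|_{W^{-1,2}}+\|\partial_i\omega_{ij}\|_{W^{-1,2}}+\|\omega\|_{W^{-1,2}}\big).
\]
By the second Bianchi identity and its contraction, $d\omega$ and $\partial_i(g^{im}\omega_{mj})$ are sums of terms $\partial\chi*\Rm$, $\chi\nabla\Rc$ and $\Gamma*\omega$. Their $W^{-1,2}$ norms are at most $C\fe$, $C\|\Rc\|_{L^2}$ and $C\|\Gamma\|_{L^7}\|\omega\|_{L^2}\le C\eps_0\|\omega\|_{L^2}$, respectively. Replacing $g^{im}$ by $\delta^{im}$ costs another $C\eps_0\|\omega\|_{L^2}$. We fix $\eps_0$ small enough to absorb these last two terms. The proof at a smaller radius is the same.
\end{proof}

\subsection{A packing estimate}\label{packingsec}

Consider the measures
\[
\mu_*=\fe^2\rho^{-4}\,\vol,\qquad\mu_s=s^{-4}\,\vol|_{\{s/2<\rho\le s\}}\quad(s>0),
\]
regarded as outer measures. Each is at most $C\rho^{-4}\vol$.

\begin{prop}\label{packingprop}
Let $\mu$ be $\mu_*$ or one of the $\mu_s$. If $E\subset M$ has diameter less than $r\le1$, then $\mu(E)\le Cr^3$.
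\end{prop}
\begin{proof}
Let $Q(N)$ be the supremum of $r^{-3}\mu(E)$ over all $r\le1$ and all sets $E$ of diameter less than $r$ on which $\cN(\cdot,r)\le N$. It is finite, since $\min_M\rho>0$. We will find $\delta=\delta(p,v)>0$ such that
\begin{equation}\label{recursion}
Q(N)\le\tfrac12Q(N)+C\big(1+Q(N-\delta)\big).
\end{equation}
Since $|\cN|\le C$, a bounded number of iterations then proves the proposition.

We choose three small parameters in the order $\eta,\zeta,\delta$. Constants $C_\zeta$ may also depend on $\eta$. We take $\delta\le\delta_\zeta$ so small that all quantities $C_\zeta\sqrt\delta$ below are of type $\Psi$.

Fix $E$ as in the definition of $Q(N)$, and rescale so that $r=1$. With $r_j=2^{-j}$, let
\[
Z_j=\{y\in E:\ \cN(y,r_j/L)\ge N-\delta,\ \ \rho(y)\le r_j/L\}.
\]
These sets decrease, and they are empty for large $j$. Each $y\in Z_j$ satisfies
\begin{equation}\label{Dsum}
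D(y,r_i)\le\delta\quad(0\le i\le j),\qquad\sum_{i\le j}D(y,r_i)\le C_\zeta\delta .
\end{equation}
A point of $E\setminus Z_j$ has $\cN(\cdot,r_j/L)<N-\delta$ or $\rho>r_j/L$. Covering by sets of diameter less than $r_j/L$, we get for every $z$
\begin{equation}\label{drop}
\mu\big(B(z,5r_j)\cap E\setminus Z_j\big)\le Q'r_j^3,\qquad Q'=C_\zeta\big(1+Q(N-\delta)\big).
\end{equation}

\smallskip\noindent\emph{Step 1: the geometry at one scale.}
For points $y_0,\dots,y_3$, define the $3\times3$ matrix
\[
\mathsf M_{\alpha\gamma}=\tfrac12\big(d(y_0,y_\alpha)^2+d(y_0,y_\gamma)^2-d(y_\alpha,y_\gamma)^2\big).
\]
For $z\in Z_j$, call the pair $(z,j)$ \emph{thick} if $Z_j\cap B(z,5r_j)$ contains four points with $\det\mathsf M\ge(\eta r_j)^6$, and \emph{thin} otherwise.

Suppose $(z,j)$ is thin, and take a maximal $10\eta r_j$-separated subset of $Z_j\cap B(z,5r_j)$. It has at most $C\eta^{-7}$ points, so Lemma~\ref{cosinelemma} maps it almost isometrically into a Euclidean space. Choose four image points successively, each as far as possible from the affine span of the previous ones. Their determinant is at most $2(\eta r_j)^6$, so the whole image lies within $2\eta r_j$ of a $2$-plane. Hence there are at most $C\eta^{-2}$ points, and
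\begin{equation}\label{thin}
\mu\big(Z_j\cap B(z,5r_j)\big)\le C\eta\,Q(N)r_j^3\qquad\text{if $(z,j)$ is thin.}
\end{equation}

Now suppose $(z,j)$ is thick, and put
\[
\beta(z,j)=\sup_{y\in Z_j\cap B(z,5r_j)}\ \ \inf_{y'\in Z_j\cap B(y,\eta^7r_j)}D(y',r_j).
\]
Then $c\kappa(r_j)\le\beta(z,j)\le\delta$. Moving the four points slightly, we can fix $y_0,\dots,y_3\in Z_j\cap B(z,6r_j)$ with $\det\mathsf M\ge\frac12(\eta r_j)^6$ and $D(y_\alpha,r_j)\le2\beta(z,j)$. Write $b_\alpha=b_{y_\alpha}$, and define on $B(z,200r_j)$
\[
\ell=\mathsf M^{-1/2}\big(b_0-b_\alpha+\tfrac12\mathsf M_{\alpha\alpha}\big)_{\alpha=1}^3,
\qquad
\fh=\big(d(y_0,\cdot)^2-|\ell|^2\big)_+^{1/2}.
\]
The map $\ell$ into $\R^3$ is harmonic, and by Lemmas~\ref{conelemma} and~\ref{cosinelemma}
\begin{equation}\label{ell}
|\nabla\ell|\le C_\eta,\quad
\fint|\langle\nabla\ell_\alpha,\nabla\ell_\gamma\rangle-\delta_{\alpha\gamma}|\le\Psi,\quad
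r_j^2\fint|\nabla^2\ell|^2\le C_\zeta\beta(z,j).
\end{equation}
Consider the Euclidean configuration of Lemma~\ref{cosinelemma}. Up to errors $\Psi r_j$, the vector $\ell(w)$ gives orthonormal coordinates of the projection of $w$ to the $3$-plane through the $y_\alpha$, and $\fh(w)$ is the distance from $w$ to that plane.

We claim that for each $\theta>0$, if $\zeta$ is small enough and $w\in B(z,100r_j)$, then
\begin{equation}\label{offspine}
\fh(w)\ge\theta r_j\quad\Longrightarrow\quad\rho(w)\ge c_{\theta,\eta}\,r_j .
\end{equation}
Indeed, the Euclidean Gram matrix of the four vectors $w-y_\alpha$ has determinant $\fh(w)^2\det\mathsf M+O(\Psi r_j^8)$. By~\eqref{cosine}, it differs by at most $(C\lambda+\Psi)r_j^2$ from the average of $\langle\nabla b_\alpha,\nabla b_\gamma\rangle$ over $B(w,\lambda r_j)$. On this ball the fields $X_\alpha=\nabla b_\alpha/(Cr_j)$ satisfy $(\lambda r_j)^2\fint|\nabla X_\alpha|^2\le C\lambda^2+\Psi$. So Proposition~\ref{fourprop} applies for a small $\lambda=\lambda(\theta,\eta)$, which proves~\eqref{offspine}.

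On $Z_j$ we have $\rho\le\zeta r_j$. So for $y\in Z_j$, with $y,w\in B(z,100r_j)$, the implication~\eqref{offspine} and Lemma~\ref{cosinelemma} give $\fh(y)\le\Psi r_j$ and
\begin{equation}\label{ellsep}
d(w,y)-\fh(w)-\Psi r_j\le|\ell(w)-\ell(y)|\le d(w,y)+\Psi r_j .
\end{equation}

\smallskip\noindent\emph{Step 2: one map serves at many scales.}
If $Z_0$ is empty or some pair $(z,0)$ is thin, then~\eqref{drop} and~\eqref{thin} already bound $\mu(E)$ by the right side of~\eqref{recursion}. Otherwise fix $z_0\in Z_0$, and let $u$ be the map $\ell$ of the pair $(z_0,0)$. Call $z\in Z_j$ \emph{good at level $j$} if $(z,i)$ is thick for all $i\le j$ and
\[
\sum_{i\le j}\beta(z,i)\le\sqrt\delta .
\]
Every point of $Z_0$ is good at level $0$. We claim that if $z$ is good at level $j$, $w\in B(z,5r_j)$ and $y\in Z_j$, then
\begin{equation}\label{sep}
\begin{aligned}
|u(w)-u(z)|&\le6r_j,\\
|u(w)-u(y)|&\ge\min\{r_j,\ d(w,y)-\fh(w)-\Psi r_j\},
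\end{aligned}
\end{equation}
where $\fh$ belongs to the pair $(z,j)$.

Use the notation of Lemma~\ref{ellipticlemma}(c) with $B_i=B(z,80r_i)$. Let $f$ be a component of $u$, let $i\le j$, and let $\ell$ belong to $(z,i)$. Choose $\lambda\in\R^3$ so that $f'=f-\lambda\cdot\ell$ has gradient orthogonal to each $\nabla\ell_\alpha$ in $L^2(B_{i+1})$. By~\eqref{ell}, $|\lambda|\le C_\eta$. We have
\begin{equation}\label{gap}
\fint_{B_{i+1}}|\nabla f'|^2\le C_\eta H_i(f')^2 .
\end{equation}
To see this, normalize the left side to be $1$, and suppose that $H_i(f')$ is small. The Poincar\'e inequality for $|\nabla f'|$ and Lemma~\ref{ellipticlemma}(b) give $|\nabla f'|\le C$ on $B_{i+1}$. Proposition~\ref{fourprop} then applies to multiples of $\nabla f',\nabla\ell_1,\nabla\ell_2,\nabla\ell_3$, and gives $\rho(z)\ge c_\eta r_i$. This contradicts $z\in Z_i$.

By~\eqref{gap} and Lemma~\ref{ellipticlemma}(b),(c),
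\[
\sum_{n\ge i}H_n(f')^2\le C_\eta H_i(f')^2 .
\]
By~\eqref{ell}, $H_n(\lambda\cdot\ell)^2\le2^{5(n-i)}C_\zeta\beta(z,i)$ for $n\ge i$. Hence there is $m=m(\eta)$ such that some $n\in(i,i+m]$ satisfies
\[
H_n(f)^2\le\tfrac12H_i(f)^2+C_\zeta\beta(z,i).
\]
Iterate this from $i=0$, where $H_0(f)^2\le C_\zeta\delta$, until the index exceeds $j$. The skipped indices are controlled by $H_{n+1}\le CH_n$. We obtain
\[
\sum_{n\le j+1}H_n(f)^2\le C_\zeta\sqrt\delta .
\]
Since $\kappa(1)\le C\delta$, Lemma~\ref{ellipticlemma}(c) and polarization show that the matrix $\fint_{B_{j+1}}\langle\nabla u_\alpha,\nabla u_\gamma\rangle$ is within $\Psi$ of the identity.

Now use~\eqref{gap} with $i=j$, together with Lemma~\ref{ellipticlemma}(b). On $B_{j+2}=B(z,20r_j)$ we can write $u=O\ell+u'$, where $|\nabla u'|\le\Psi$ and the constant matrix $O$ is within $\Psi$ of an orthogonal one. So~\eqref{ellsep} holds with $u$ in place of $\ell$ on $B(z,20r_j)$. This proves~\eqref{sep} when $d(y,z)<20r_j$. Otherwise choose $0\le i<j$ with $10r_i\le d(y,z)<20r_i$. The same statement at level $i$ gives $|u(y)-u(z)|\ge\frac9{10}d(y,z)\ge18r_j$, and~\eqref{sep} follows again.

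\smallskip\noindent\emph{Step 3: a Carleson estimate.}
For $\xi\in\R^3$ let
\[
F_i(\xi)=\inf\{D(y',r_i):\ y'\in Z_i,\ |u(y')-\xi|<\eta^7r_i/4\},
\]
with $F_i(\xi)=0$ if there is no such $y'$. These are Borel functions which vanish outside $\BB(u(z_0),7)$. For fixed $\xi$ the sets of competitors decrease with $i$. Take a point of the last nonempty one and apply~\eqref{Dsum}. This gives $\sum_iF_i(\xi)\le C_\zeta\delta$, and so
\begin{equation}\label{carleson}
\sum_i\int_{\R^3}F_i\le C_\zeta\delta .
\end{equation}

Let $(z,i)$ be thick, with $z$ good at level $i$ or $i-1$. Let $y\in Z_i\cap B(z,5r_i)$ and $|\xi-u(y)|<\eta^7r_i/4$. Then $y$ is a competitor for $F_i(\xi)$, and by~\eqref{sep} every competitor lies in $B(y,\eta^7r_i)$. So $F_i(\xi)$ is at least the infimum in the definition of $\beta(z,i)$. Integrating in $\xi$ and taking the supremum over $y$, we get
\begin{equation}\label{betabound}
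\beta(z,i)\le C_\eta\,r_i^{-3}\int_{\BB(u(z),13r_i)}F_i .
\end{equation}

\smallskip\noindent\emph{Step 4: the stopped balls.}
Call $B(z,r_j)$ \emph{stopped} if $z\in Z_j$ is good at level $j-1$ but not at level $j$. Select a disjoint family of stopped balls whose $5$-fold dilates cover all the stopped balls. Given two selected balls with levels $j\le j'$, apply~\eqref{sep} at level $j-1$ to their centres. This shows that the Euclidean balls $\BB(u(z),r_j/4)$ are disjoint. They lie in $\BB(u(z_0),7)$, so the selected balls satisfy $\sum r_j^3\le C$ with an absolute constant. By~\eqref{drop} and~\eqref{thin}, the dilates of the thin ones contribute at most $C\eta Q(N)+CQ'$ to $\mu(E)$.

If a selected ball is thick, then $\sum_{i\le j}\beta(z,i)>\sqrt\delta$. By~\eqref{betabound}, every $\xi\in\BB(u(z),r_j/4)$ then satisfies
\[
\sqrt\delta\le C_\eta\sum_ir_i^{-3}\int_{\BB(\xi,14r_i)}F_i .
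\]
Integrate in $\xi$ and use~\eqref{carleson}. We find that $\sum r_j^3\le C_\zeta\sqrt\delta$ over the thick selected balls. So their dilates contribute at most $C_\zeta\sqrt\delta\,Q(N)$.

\smallskip\noindent\emph{Step 5: the remaining points.}
Let $E_j$ be the set of $x\in E$ which lie in no stopped ball, and for which $j$ is the largest index with $d(x,Z_j)<r_j$. These sets cover what remains of $E$. A point of $Z_j$ at distance less than $r_j$ from $x\in E_j$ is good at level $j$, since otherwise $x$ would lie in a stopped ball.

Let $P_j$ be a maximal $r_j$-separated set of points which are good at level $j$. Then the sets $E_{z,j}=E_j\cap B(z,2r_j)$, $z\in P_j$, cover $E_j$. By~\eqref{sep}, the points $u(z)$, $z\in P_j$, are $r_j/2$-separated. With~\eqref{betabound} and~\eqref{carleson}, this gives
\begin{equation}\label{net}
\#P_j\le Cr_j^{-3},\qquad\sum_j\sum_{z\in P_j}\beta(z,j)\,r_j^3\le C_\zeta\delta .
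\end{equation}

Call $(z,j)$ \emph{porous} if some $w$ with $d(w,E_{z,j})<r_j/8$ has $\fh(w)<r_j/8$. Choose one such $w$ for each porous pair. Then $d(w,Z_{j+1})\ge3r_j/8$. By~\eqref{sep}, every $\xi\in\BB(u(w),r_j/10)$ satisfies
\[
|\xi-u(z)|\le7r_j,\qquad\operatorname{dist}(\xi,u(Z_{j+1}))\ge r_j/10 .
\]
If the same $\xi$ also occurs at a level $j'>j$, then $r_j/10\le7r_{j'}$, so $j'\le j+6$. At a given level it occurs for boundedly many $z$. Thus the balls $\BB(u(w),r_j/10)$ have bounded overlap, and $\sum r_j^3\le C$ over the porous pairs. Since $E_{z,j}$ misses $Z_{j+1}$, \eqref{drop} shows that these pairs contribute at most $CQ'$.

Finally, suppose $(z,j)$ is not porous, and let $x\in E_{z,j}$. Then $\fh\ge r_j/8$ on $B(x,r_j/8)$. By~\eqref{offspine} and the Lipschitz property of $\rho$,
\[
c_\eta r_j\le\rho(x)\le3r_j .
\]
If $\mu=\mu_s$, then only $C_\eta$ levels $j$ can contribute, and by~\eqref{net} each contributes at most $C_\eta$. If $\mu=\mu_*$, we claim that
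\begin{equation}\label{ebound}
\fe(x)^2\le C_\zeta\,\beta(z,j).
\end{equation}
Given this, \eqref{net} shows that the total contribution is at most $C_\zeta$.

To prove~\eqref{ebound}, scale so that $\rho(x)=1$ and work in a harmonic chart. By Schauder estimates, the functions $b_0,\dots,b_3$ of $(z,j)$ are bounded by $C_\eta$ in $C^2(B(x,\frac12))$. Hence the fields $\nabla b_\alpha$ are bounded in $W^{1,p}$, and~\eqref{cosine} holds uniformly on $B(x,\frac1{50})$. Since $\fh\ge r_j/8$ on this ball, the four fields are uniformly independent there. The Ricci identity expresses $\Rm(\cdot,\cdot)\nabla b_\alpha$ as a skew-symmetrization of $\nabla(\nabla^2b_\alpha-g)$. Using this and Lemma~\ref{divlemma}, we get
\[
\|\Rm(\cdot,\cdot)\nabla b_\alpha\|_{W^{-1,2}}^2\le C_\zeta\beta(z,j),\qquad
\|\Rc\|_{W^{-1,2}}\le C\kappa(r_j)\le C\beta(z,j).
\]
An algebraic curvature tensor which annihilates four independent vectors lives on their $3$-dimensional orthogonal complement, where it is determined by its Ricci tensor. So $\Rm$ is a linear function of $\Rc$ and the $\Rm(\cdot,\cdot)\nabla b_\alpha$. The coefficients are smooth functions of $g$ and the $\nabla b_\alpha$, and are therefore bounded in $W^{1,p}$. This proves~\eqref{ebound}.

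\smallskip
Adding the contributions of Steps 4 and 5, we have
\[
\mu(E)\le\big(C\eta+C_\zeta\sqrt\delta\big)Q(N)+C_\zeta\big(1+Q(N-\delta)\big),
\]
where $C$ does not depend on $\eta$. Choosing $\eta$, then $\zeta$, then $\delta$ small gives~\eqref{recursion}.
\end{proof}

\begin{rmk}
The scheme of this proof comes from the neck analysis of Jiang--Naber~\cite{JN} and Cheeger--Jiang--Naber~\cite{CJN}. In particular, the induction on the drop of a monotone quantity, the control of a harmonic map by a square sum of Hessians, and the bound on curvature in a neck by the pinching are ideas from those papers. Their theorems require Ricci bounds and are not used here. Our argument is shorter for two reasons. Proposition~\ref{fourprop} supplies the gap~\eqref{gap}, and Step 3 averages against Lebesgue measure on $\R^3$, so no lower Ahlfors bound is needed.
\end{rmk}

\subsection{The main theorem}

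We now drop the standing assumptions of Section~\ref{noncollapsedsec}. In particular $M$ need not be compact or complete.

\begin{thm}\label{mainthm}
Let $7<p<\infty$ and $\Lambda,v>0$. Let $\ph$ be a \G-structure on $M$, and suppose that $B(x_0,4)$ has compact closure. Assume one of the following:
\begin{enumerate}
\item[(i)] $\|T\|_{L^p(B(x_0,3))}\le\Lambda$, and $V(x,r)\ge vr^7$ for all $x\in B(x_0,3)$ and $r\le1$;
\item[(ii)] $|T|\le\Lambda$ on $B(x_0,4)$, and $V(x_0,1)\ge v$.
\end{enumerate}
Then there is $C=C(p,\Lambda,v)$ such that
\begin{equation}\label{mainL2}
\boxed{\ \int_{B(x_0,1)}|\Rm|^2\le C+C\int_{B(x_0,2)}|\nabla_iT_{jl}-\nabla_jT_{il}|^2\ }
\end{equation}
and, for all $s>0$,
\begin{equation}\label{mainvol}
\boxed{\ \Vol\{x\in B(x_0,1):\rho(x)\le s\}\le Cs^4\ }
\end{equation}
The estimate~\eqref{mainL2} also holds with $|\Rc|^2$ as the integrand on the right.
\end{thm}
\begin{proof}
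By Lemma~\ref{localizelemma} we may assume that $M$ is compact. In case (ii), take $\varrho\le1$ equal to $1$ on $B(x_0,3.5)$ and to a very small constant outside $B(x_0,4)$, with $|d\varrho|\le3$. By~\eqref{conformal}, $|\tilde T|\le\Lambda+8$. Then~\eqref{BG}, applied along chains of balls, gives (i) with different constants.

Assume (i). Take $\varrho$ equal to $1$ on $B(x_0,2.2)$ and to a constant $s_*$ outside $B(x_0,2.8)$, with $s_*\le\varrho\le1$ and $|d\varrho|\le2$. A $\tilde g$-ball $\tilde B$ of radius $r\le\frac1{20}$ about $y$ lies between the $g$-balls of radii $\varrho(y)r/2$ and $2\varrho(y)r$, and on these $\varrho$ is comparable to $\varrho(y)$. We claim that, with respect to $\tilde g$,
\[
\Vol(\tilde B)\ge cr^7,\qquad\fint_{\tilde B}|\tilde T|^p\le Cr^{-7}.
\]
For $y\in B(x_0,2.9)$ this follows from (i) and~\eqref{conformal}, since $\varrho^{p-7}\le1$. For all other $y$ it holds once $s_*$ is small enough, because $M$ is smooth and compact. So $\tilde\ph$ satisfies the assumptions of Section~\ref{noncollapsedsec} at some scale $R(p,\Lambda,v)$. It agrees with $\ph$ on $B(x_0,2.2)$, so we may replace $\ph$ by $\tilde\ph$.

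Cover $B(x_0,2)$ by boundedly many small balls. Proposition~\ref{packingprop} gives $\mu_s(B(x_0,2))\le C$ and $\mu_*(B(x_0,2))\le C$. Using the first bound for $s,s/2,s/4,\dots$ proves~\eqref{mainvol}.

Next, divide the estimate of Lemma~\ref{locallemma} by $\rho(x)^7$, and integrate over those $x\in B(x_0,1.1)$ with $\rho(x)\le2$. Since $\rho$ is $1$-Lipschitz, Fubini's theorem gives
\[
\int_{B(x_0,1)\cap\{\rho\le1\}}|\Rm|^2\le C\mu_*(B(x_0,2))+C\int_{B(x_0,2)}|\Rc|^2 .
\]
The set $B(x_0,1)\cap\{\rho>1\}$ is covered by boundedly many balls of radius $\frac1{200}$, to which the last statement of Lemma~\ref{locallemma} applies. This proves the estimate with $|\Rc|^2$ on the right. Finally $\int_{B(x_0,2)}|T|^4\le C$, so~\eqref{ricbound} gives~\eqref{mainL2}.
\end{proof}

\section{Applications and examples}\label{applicationsec}

In this section we apply our estimates to limits and to general flows, and then test the hypotheses of Theorem~\ref{mainthm}.

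\subsection{Limits and flows}

\begin{cor}
Let $(M_i,\ph_i,x_i)$ be complete, with $|T_i|\le\Lambda$ and $V(x_i,1)\ge v$. Then a subsequence converges in the pointed Gromov--Hausdorff sense to a space $M_\infty$. There is a closed set $\Sigma\subset M_\infty$ of locally finite $3$-dimensional Hausdorff measure whose complement is a $7$-manifold. On this complement the $\ph_i$ converge, after pulling back by diffeomorphisms, locally uniformly and weakly in $W^{1,p}_{\rm loc}$ to a \G-structure.
\end{cor}
\begin{proof}
Corollary~\ref{completecor} gives the convergence, and also lower volume bounds at bounded distance from $x_i$. We may assume that the functions $\min(\rho_i,1)$ converge. Let $\Sigma$ be the zero set of their limit. A bounded $s$-separated subset of $\Sigma$ yields, for large $i$, disjoint balls of radius $s/3$ inside $\{\rho_i\le s\}$. By~\eqref{mainvol} it has at most $Cs^{-3}$ points. Away from $\Sigma$ there are harmonic charts of definite size, in which $g_i$ and $\ph_i$ are bounded in $W^{1,p}$. The convergence then follows as in~\cite{A,AC}.
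\end{proof}

A general flow is $\partial_t\ph_{ijk}=h_{il}\ph_{ljk}+h_{jl}\ph_{ilk}+h_{kl}\ph_{ijl}+X_l\psi_{lijk}$, with $h$ symmetric. By~\cite[Corollary 3.2 and Theorem 3.8]{K}, we have $\partial_tg=2h$ and
\[
\partial_tT_{ij}=T_{il}h_{lj}+T_{il}X_m\ph_{mlj}+S_{ij},\qquad
S_{ij}=(\nabla_kh_{li})\ph_{klj}+\nabla_iX_j .
\]

\begin{cor}
Let $\ph(t)$, $0\le t<\tau\le\infty$, be any flow on a compact manifold with
\[
\int_0^\tau\big(\|h\|_{L^\infty}+\|S\|_{L^p}\big)\,dt<\infty .
\]
Then the harmonic radius of $\ph(t)$ is bounded below, and $\int_M|\Rm|^2\le C+C\int_M|d^\nabla T|^2$, uniformly in $t$.
\end{cor}
\begin{proof}
Since $X_m\ph_{mlj}$ is skew-symmetric, $\partial_t|T|^2\le C|h||T|^2+2|T||S|$. So $\|T\|_{L^p}$ stays bounded, by Gronwall's inequality. The metrics converge uniformly to a continuous metric as $t\to\tau$. Hence small balls have almost Euclidean volume, uniformly in $t$, and~\eqref{small} holds at a fixed scale. Now apply Lemma~\ref{andersonlemma} and Theorem~\ref{mainthm}.
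\end{proof}

\subsection{Sharpness}

The product of $\R^3$ with a hyperk\"ahler ALE space is torsion-free, and such products give the usual examples; compare~\cite{JN}. Take the Eguchi--Hanson space, scaled so that its central sphere has size $s$. On a unit ball, $\int|\Rm|^q$ is comparable to $s^{4-2q}$ for $q\ge2$, and $\{\rho\le Cs\}$ has volume at least $cs^4$. So the exponent $2$ in~\eqref{mainL2} and the exponent $4$ in~\eqref{mainvol} cannot be increased. The ALE spaces of type $A_n$ have $\int|\Rm|^2\to\infty$ as $n\to\infty$, so the constant in~\eqref{mainL2} must depend on $v$.

Finally, the range $p>7$ is exactly the range in which~\eqref{mainvol} holds. We do not claim this for~\eqref{mainL2}.

\begin{prop}
Let $g_0$ be a flat metric on the $7$-torus. For every $s>0$ there is a \G-structure with $g_0\le g\le4g_0$, $\|T\|_{L^7}\le s$, and $\rho\le s$ everywhere. This holds whichever exponent is used to define $\rho$.
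\end{prop}
\begin{proof}
Let $\chi:\R\to[0,\frac12]$ be smooth, with compact support in $(-\infty,0)$. On $\R^7$ let $\ph=f^3\ph_0$, where $\ph_0$ is the standard structure and $f(x)=\exp\int_{\log|x|}^\infty\chi$. In the coordinate $y=f(x)x$ the metric is
\[
(1-\chi)^{-2}\,d|y|^2+|y|^2g_{S^6}.
\]
So it lies between the Euclidean metric and four times that metric, and the structure is standard outside the unit ball. By the formula in the proof of Lemma~\ref{localizelemma}, $\int|T|^7=c\int\chi^7$.

Let $w$ be harmonic near the closed unit ball. Its component $\phi$ along a first spherical harmonic, as a function of $\sigma=\log|x|$, satisfies
\[
\phi''+5(1-\chi)\phi'=6\phi ,
\]
and it is a multiple of $\exp\sigma$ near $-\infty$. If $\phi\not\equiv0$, the Riccati equation for $\phi'/\phi$ shows that $\phi'/\phi\ge1$. Hence $|\phi(\sigma)|\le|\phi(0)|\exp\sigma$ for $\sigma\le0$, and
\[
|\nabla w(0)|_g\le Cf(0)^{-1}\operatorname*{osc}_{|x|\le1}w .
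\]
If $\int\chi$ is large, this is incompatible with $\frac12\le|\nabla w|\le2$. So no chart in the definition of $\rho$ can contain the closed unit ball.

We can keep $\int\chi$ large while making $\int\chi^7$ arbitrarily small, and $\int|T|^7$ is scale invariant. Now insert into the flat torus enough small disjoint copies of this ball that every ball of radius $s$ contains one of them.
\end{proof}

\end{document}
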